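# Robust Low-Rank Approximation within a Factor $\tilde O(k^{2/3})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper gives a polynomial-time algorithm for entrywise $\ell_1$ low-rank approximation whose approximation factor is sublinear in the rank. For every real matrix and every $k$, it returns a matrix of rank at most $k$ whose error is within $O(k^{2/3}\log^{7/6}2k)$ of the optimum. The factor does not depend on the size of the matrix, and no condition is placed on the input. The bound follows from an oracle inequality in which only the cut norm of the optimal residual is amplified. The main tool is an $O(N^{1/3})$-approximation for choosing weights that maximize the sum of the $t$ largest of $N$ weighted least squares values.

## 1 Introduction

Principal component analysis (PCA) minimizes squared errors, so a few large entries can determine its output. A standard remedy is to minimize absolute errors instead (Ke and Kanade, 2005). The resulting problem is NP-hard already at rank one (Gillis and Vavasis, 2018), and Woodruff (2014) asked how well it can be approximated. Song, Woodruff and Zhong (2017) gave the first guarantees, and much work has followed. However, the published algorithms whose factor is sublinear in the target rank either take time exponential in that rank or return a matrix of larger rank.

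We study the problem with neither relaxation. Given $A\in\mathbb R^{n\times m}$ and an integer $k\ge1$, let
$$\mathrm{OPT}=\min_{\operatorname{rank}L\le k}\|A-L\|_1,\qquad \|M\|_1=\sum_{i,j}|M_{ij}|. \tag{1}$$
The question is whether a matrix of rank at most $k$ with error $o(k)\cdot\mathrm{OPT}$ can be found in time polynomial in $n$, $m$ and $k$.

Our first contribution is a positive answer, with factor $O(k^{2/3}\log^{7/6}2k)$. The algorithm represents each column of $A$ by a short vector. It then repeatedly runs a weighted PCA on these vectors and discards some of the smallest components. We call it *the peeling PCA*. Its output $\hat L$ satisfies
$$\|\hat L-L\|_1\le O(k^{2/3}\log^{7/6}2k)\,\|A-L\|_\square$$
simultaneously for all $L$ of rank at most $k$. Here $\|\cdot\|_\square$ is the $\infty\to1$ norm, which is equivalent to the cut norm and never exceeds $\|\cdot\|_1$.

Our second contribution is the rule for choosing the weights. The difficulty is that the weights suited to the optimal residual are unknown, and searching for them is a nonconvex problem. We show that they make several diagonal entries of an inverse second moment matrix large. We then maximize the sum of the largest such entries to within $O(N^{1/3})$, where $N$ is the length of the short vectors. This step determines the exponent $2/3$.

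Several papers give guarantees for (1). Song, Woodruff and Zhong (2017) obtain the factor $\mathrm{poly}(k)\log m$ at rank $k$ in polynomial time. Chierichetti et al. (2017) obtain $k+1$ by enumerating $m^{O(k)}$ sets of columns. Ban et al. (2019) obtain $1+\varepsilon$ in time $(nm)^{\mathrm{poly}(k/\varepsilon)}$ for bounded integer entries, and Anderson, Bakshi and Hopkins (2026) prove an analogue for $\ell_p$ errors with even $p>2$. Closest to us are Mahankali and Woodruff (2021). Their factors are $\tilde O(\sqrt k)$ at rank $\tilde O(k)\log m$, $\tilde O(k)$ at rank $\tilde O(k^2)$, and $\mathrm{poly}(k)$ at rank $k$. Woodruff and Yasuda (2023) extend the first of these to other losses. Our result combines three properties that none of these has together. First, the rank is at most $k$. Second, the running time is polynomial for every $k$. Third, the factor is sublinear in $k$ and free of $n$ and $m$.

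We draw on earlier techniques. The short vectors come from the row sampling theorem of Cohen and Peng (2015). The rescaling that precedes it is a two-sided variant of the determinant principle of Lewis (1978). The weight problem resembles minimum $k$-union (Chlamtáč, Dinitz and Makarychev, 2017). Our treatment of it follows an idea of Chlamtáč, Makarychev and Vakilian (2023) for red-blue set cover: bound the degrees, guess an element of the optimum, and solve a relaxation on its neighborhood. Our problem comes with no graph, so we construct one from a minimax program.

Section 2 describes the algorithm, and Section 3 treats the choice of weights. Section 4 states the approximation guarantees, and Section 5 concludes. The appendices contain the proofs.

We use the following notation. The Euclidean norm is $\|\cdot\|$, the operator and Frobenius norms are $\|\cdot\|_2$ and $\|\cdot\|_F$, and $\sigma_l$ is the $l$th largest singular value. The orthogonal projection onto $V$ is $\Pi_V$. The set of probability vectors in $\mathbb R^m$ with positive entries is $\Delta_m$. For positive vectors $p,q$, put $D_p=\operatorname{diag}(p)$ and
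$$M[p,q]=D_p^{-1/2}MD_q^{-1/2},\qquad \|M\|_\square=\max_{\|y\|_\infty\le1}\|My\|_1,\qquad \delta_k(M)=\min_{\operatorname{rank}L\le k}\|M-L\|_\square .$$
Logarithms are natural, and $\tilde O$ hides powers of $\log 2k$. Running times count operations on real numbers, with a singular value decomposition counted as polynomially many operations. All iteration counts are bounded in terms of the dimensions alone.

## 2 The Peeling PCA

We start with a matrix $C\in\mathbb R^{N\times m}$ that has few rows, and write $c_1,\dots,c_m$ for its columns. We seek a subspace $V$ of dimension at most $k$ for which $\sum_j\|c_j-\Pi_Vc_j\|$ is small. For any subspace $F$ and any $q\in\Delta_m$, the Cauchy–Schwarz inequality gives
$$\sum_{j}\|\Pi_Fc_j\|\le\Big(\sum_j\|\Pi_Fc_j\|^2/q_j\Big)^{1/2}. \tag{2}$$
So a small principal component is cheap to discard, whichever weights produced it.

For a subspace $V$ of the column space $\operatorname{col}(C)$ and a positive vector $q$, define
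$$\Sigma(q)=\Pi_VCD_q^{-1}C'\Pi_V,\qquad \mathcal G_i=\{g\in\mathbb R^m:\Pi_VCg=\Pi_Ve_i\},\quad i\le N, \tag{3}$$
where $e_i$ is the $i$th coordinate vector. Since $\Pi_VC$ maps onto $V$, the matrix $\Sigma(q)$ is positive definite on $V$, and each $\mathcal G_i$ is a nonempty affine space. Let
$$h_i(q)=\min_{g\in\mathcal G_i}\sum_jq_jg_j^2,\qquad \Lambda_t(q)=\max_{|I|\le t}\sum_{i\in I}h_i(q). \tag{4}$$
The number $h_i(q)$ is the $i$th diagonal entry of the pseudoinverse of $\Sigma(q)$. A large value of $\Lambda_t(q)$ therefore forces small eigenvalues.

**Peeling.** Start from $V=\operatorname{col}(C)$. While $t=\dim V-k$ is positive, do the following.

1. Choose $\hat q\in\Delta_m$ by applying the procedure of Section 3 to $t$ and the spaces in (3).
2. Compute the eigenvalues $0<\mu_1\le\mu_2\le\cdots$ of $\Sigma(\hat q)$ on $V$, with orthonormal eigenvectors. Let $s\in\{1,\dots,t\}$ minimize $\mu_s/s$.
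3. Let $F$ be the span of the first $s$ eigenvectors, and replace $V$ by $V\cap F^\perp$.

We now turn to a general matrix $A$. If $\operatorname{rank}A\le k$, we return $A$. Otherwise we take three steps.

**Step 1 (rescaling).** If $\operatorname{rank}A\le2k$, let $B=A$. If not, for $x\in\mathbb R^n$ and $y\in\mathbb R^m$ let $p(x)$ and $q(y)$ be the probability vectors proportional to $(e^{x_i})$ and $(e^{y_j})$. Minimize
$$\Theta(x,y)=\sum_{l=1}^{2k}\log\sigma_l\big(A[p(x),q(y)]\big)\quad\text{over}\quad[-\log n,\log3]^n\times[-\log m,\log 3]^m \tag{5}$$
to additive accuracy $1/10$. This is a convex problem by Lemma C.2. With the resulting weights $p,q$, define $B$ by letting $B[p,q]$ be the rank-$2k$ truncated singular value decomposition of $A[p,q]$.

**Step 2 (row sampling).** Use Lemma C.4 to draw $S\in\mathbb R^{N\times n}$, with $N=O(k\log2k)$, such that with probability at least $9/10$,
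$$\|x\|_1\le\|Sx\|_1\le2\|x\|_1\quad\text{for all }x\in\operatorname{col}(B). \tag{6}$$
If $S$ is not injective on $\operatorname{col}(B)$, then (6) has failed and we return $0$.

**Step 3 (peeling).** Apply peeling to $C=SB$, obtaining $V$. Return the matrix $\hat L$ whose $j$th column is the unique $x\in\operatorname{col}(B)$ with $Sx=\Pi_Vc_j$.

**Remark 2.1.** The output always has rank at most $\dim V\le k$. Only Step 2 is random. Step 3 takes at most $k$ rounds, because $\operatorname{rank}C\le 2k$.

## 3 Choosing the Weights

In this section, $\mathcal G_1,\dots,\mathcal G_N$ are arbitrary nonempty affine subspaces of $\mathbb R^m$ given by linear equations, and $1\le t\le N$. Each $h_i$ in (4) is concave, nondecreasing in every coordinate, and homogeneous of degree one. The function $\Lambda_t$ is a maximum of concave functions and need not be concave.

Write $g=(g^1,\dots,g^N)$ for a point of $\mathcal G=\mathcal G_1\times\dots\times\mathcal G_N$. Given nonnegative convex quadratic functions $\ell_1,\dots,\ell_R$ on $\mathcal G$, Lemma A.1 computes $x\in\Delta_R$ and $\bar g\in\mathcal G$ such that
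$$\max_r\ell_r(\bar g)\le4\Psi(x),\qquad\text{where }\Psi(x)=\min_{g\in\mathcal G}\sum_rx_r\ell_r(g). \tag{7}$$
We call $(x,\bar g)$ a *minimax pair*. The procedure has three parts.

(a) Compute a minimax pair for the $(N+1)m$ functions
$$\ell_{0j}(g)=\frac tN\sum_{i=1}^N(g_j^i)^2,\qquad \ell_{ij}(g)=(g^i_j)^2,\qquad 1\le i\le N,\quad 1\le j\le m .$$
Write its multipliers as $x^0,x^1,\dots,x^N\in\mathbb R^m$, and put $\omega_{ij}=(\bar g^i_j)^2$. Split $\{1,\dots,N\}$ arbitrarily into $\lceil N/t\rceil$ groups of size at most $t$. For each group $I$, form $q^I=(t/N)x^0+\sum_{i\in I}x^i$.

(b) For each $j\le m$, compute a minimax pair for the $m$ functions $g\mapsto\sum_i\omega_{ij}(g^i_l)^2$, $l\le m$. Let $q^{(j)}\in\Delta_m$ be its multiplier.

(c) Among the vectors $q^I/\|q^I\|_1$ and $q^{(j)}$, return one with the largest value of $\Lambda_t$. Call it $\hat q$.

To state the guarantee, let
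$$\beta_t=\min\Big\{t,\ \frac Nt,\ \max\big(\sqrt t,\sqrt{N/t}\big)\Big\}.$$

**Theorem 3.1.** *The procedure is deterministic, runs in time polynomial in $N$ and $m$, and satisfies*
$$\Lambda_t(q)\le8\beta_t\,\Lambda_t(\hat q)\le 8N^{1/3}\Lambda_t(\hat q)\qquad\text{for all }q\in\Delta_m .$$

The first two terms of $\beta_t$ come from part (a), and by themselves they give only $\sqrt N$. The third comes from part (b), where the array $\omega$ is used in two ways. Its rows give the linear upper bounds $h_i(q)\le\sum_j\omega_{ij}q_j$. Its columns give the concave objectives $\sum_i\omega_{ij}h_i(q)$, which can be maximized. Combining the two bounds $\sum_ih_i(q)^2$ for all $q$ at once.

## 4 Approximation Analysis

We first bound the error of peeling, and then the error of the full algorithm.

### 4.1 Matrices with Few Rows

**Theorem 4.1.** *For every $C\in\mathbb R^{N\times m}$, peeling runs in deterministic polynomial time and returns $V\subseteq\operatorname{col}(C)$ with $\dim V\le k$ and*
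$$\sum_{j=1}^m\|c_j-\Pi_Vc_j\|\le112\,N^{1/6}\sqrt{\log(eN)}\;\delta_k(C).$$

The proof shows that when $t$ dimensions remain to be removed, each dimension removed in that round costs at most $8\delta_k(C)\sqrt{\beta_t\log(eN)}/t$. Every round is compared with the same best approximation of $C$. Hence the errors of different rounds add and do not compound.

### 4.2 General Matrices

**Theorem 4.2.** *There is an absolute constant $c$ with the following property. Put $\alpha_k=c\,k^{2/3}\log^{7/6}(2k)$. For every $A\in\mathbb R^{n\times m}$ and $k\ge1$, the peeling PCA runs in time polynomial in $n$, $m$ and $k$, and returns $\hat L$ of rank at most $k$. With probability at least $9/10$, every $L$ of rank at most $k$ satisfies*
$$\|\hat L-L\|_1\le\alpha_k\|A-L\|_\square. \tag{8}$$
*On the same event,*
$$\|A-\hat L\|_1\le\min_{\operatorname{rank}L\le k}\big\{\|A-L\|_1+\alpha_k\|A-L\|_\square\big\}\le(1+\alpha_k)\,\mathrm{OPT}. \tag{9}$$

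The exponent is $2/3=1/2+1/6$. Passing from Euclidean to absolute errors in $\mathbb R^N$ costs $N^{1/2}$, and Theorem 4.1 costs $N^{1/6}$.

Three consequences are worth noting. First, the best of $r$ independent runs satisfies (9) with probability at least $1-10^{-r}$. Second, the leading constant in (9) is one. The factor is therefore $1+\varepsilon$ whenever an optimal residual has $\square$-norm at most $\varepsilon\,\mathrm{OPT}/\alpha_k$. Third, the quantile loss $u(\tau-1\{u\le0\})$ lies between $\min(\tau,1-\tau)|u|$ and $\max(\tau,1-\tau)|u|$. So the same $\hat L$ is an $O(\alpha_k)$-approximation under that loss for each fixed $\tau\in(0,1)$.

## 5 Conclusion

We showed that entrywise $\ell_1$ low-rank approximation admits a factor $\tilde O(k^{2/3})$ in polynomial time, with no increase in rank and no assumption on the matrix. We have not proved a matching lower bound, and the best exponent attainable in polynomial time remains open.

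## References

Anderson, P., A. Bakshi and S. B. Hopkins (2026): "Entrywise Low-Rank Approximation and Matrix $p\to q$ Norms via Global Correlation Rounding," arXiv:2604.22699.

Arora, S., E. Hazan and S. Kale (2012): "The Multiplicative Weights Update Method: A Meta-Algorithm and Applications," *Theory of Computing*, 8.

Ban, F., V. Bhattiprolu, K. Bringmann, P. Kolev, E. Lee and D. P. Woodruff (2019): "A PTAS for $\ell_p$-Low Rank Approximation," *SODA*.

Chierichetti, F., S. Gollapudi, R. Kumar, S. Lattanzi, R. Panigrahy and D. P. Woodruff (2017): "Algorithms for $\ell_p$ Low Rank Approximation," *ICML*.

Chlamtáč, E., M. Dinitz and Y. Makarychev (2017): "Minimizing the Union: Tight Approximations for Small Set Bipartite Vertex Expansion," *SODA*.

Chlamtáč, E., Y. Makarychev and A. Vakilian (2023): "Approximating Red-Blue Set Cover and Minimum Monotone Satisfying Assignment," arXiv:2302.00213.

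Cohen, M. B. and R. Peng (2015): "$\ell_p$ Row Sampling by Lewis Weights," *STOC*; arXiv:1412.0588.

Gillis, N. and S. A. Vavasis (2018): "On the Complexity of Robust PCA and $\ell_1$-Norm Low-Rank Matrix Approximation," *Mathematics of Operations Research*, 43.

Ke, Q. and T. Kanade (2005): "Robust $L_1$ Norm Factorization in the Presence of Outliers and Missing Data by Alternative Convex Programming," *CVPR*.

Lewis, D. R. (1978): "Finite Dimensional Subspaces of $L_p$," *Studia Mathematica*, 63.

Mahankali, A. V. and D. P. Woodruff (2021): "Optimal $\ell_1$ Column Subset Selection and a Fast PTAS for Low Rank Approximation," *SODA*.

Nesterov, Y. (2004): *Introductory Lectures on Convex Optimization*, Kluwer.

Pisier, G. (2012): "Grothendieck's Theorem, Past and Present," *Bulletin of the American Mathematical Society*, 49.

Sezginer, R. S. and M. L. Overton (1990): "The Largest Singular Value of $e^XA_0e^{-X}$ Is Convex on Convex Sets of Commuting Matrices," *IEEE Transactions on Automatic Control*, 35.

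Song, Z., D. P. Woodruff and P. Zhong (2017): "Low Rank Approximation with Entrywise $\ell_1$-Norm Error," *STOC*.

Woodruff, D. P. (2014): "Sketching as a Tool for Numerical Linear Algebra," *Foundations and Trends in Theoretical Computer Science*, 10.

Woodruff, D. P. and T. Yasuda (2023): "New Subset Selection Algorithms for Low Rank Approximation: Offline and Online," *STOC*.

## Appendix A – Proof of Theorem 3.1

### A.1 Proof of Theorem 3.1

The procedure calls Lemma A.1 exactly $m+1$ times, so it runs in polynomial time. Put $\hat\Lambda=\Lambda_t(\hat q)$. The minimization in part (a) separates over $i$, and its value at the computed multipliers is
$$\Psi=\sum_{i=1}^Nh_i\big((t/N)x^0+x^i\big).$$
For $i\in I$ we have $q^I\ge(t/N)x^0+x^i$ coordinatewise. Also $\sum_I\|q^I\|_1\le2$, because $\lceil N/t\rceil\,t/N\le2$ and the multipliers sum to one. Monotonicity and homogeneity give
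$$\Psi\le\sum_I\Lambda_t(q^I)\le\hat\Lambda\sum_I\|q^I\|_1\le2\hat\Lambda .$$
With $b=8\hat\Lambda$, (7) therefore yields
$$\omega_{ij}\le b,\qquad\sum_i\omega_{ij}\le bN/t\qquad\text{for all }i,j. \tag{A.1}$$

Fix $q\in\Delta_m$. Since $\bar g^i\in\mathcal G_i$,
$$h_i(q)\le\sum_jq_j\omega_{ij}. \tag{A.2}$$
By (A.1) and (A.2), $h_i(q)\le b$ for each $i$, and $\sum_ih_i(q)\le bN/t$. Hence
$$\Lambda_t(q)\le8\min(t,N/t)\,\hat\Lambda. \tag{A.3}$$
This proves the theorem if $b=0$, so suppose $b>0$.

Let $\kappa=\max(1,N/t^2)$. By (A.1), for each $j$ the vector $(\omega_{ij}/(b\kappa))_{i\le N}$ lies in $[0,1]^N$ and has sum at most $t$. Its inner product with a nonnegative vector is thus at most the sum of the $t$ largest entries of that vector. Applying the last assertion of Lemma A.1 to part (b), we get
$$\sum_i\omega_{ij}h_i(q)\le4\sum_i\omega_{ij}h_i(q^{(j)})\le4b\kappa\,\Lambda_t(q^{(j)})\le32\kappa\hat\Lambda^2. \tag{A.4}$$
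Multiply (A.2) by $h_i(q)$, sum over $i$, and use (A.4):
$$\sum_ih_i(q)^2\le\sum_jq_j\sum_i\omega_{ij}h_i(q)\le32\kappa\hat\Lambda^2 .$$
The Cauchy–Schwarz inequality now gives
$$\Lambda_t(q)^2\le t\sum_ih_i(q)^2\le32\max(t,N/t)\,\hat\Lambda^2. \tag{A.5}$$
Together, (A.3) and (A.5) show that $\Lambda_t(q)\le8\beta_t\hat\Lambda$.

Finally, $\beta_t\le N^{1/3}$. This follows from the first term of $\beta_t$ when $t\le N^{1/3}$, from the second when $t\ge N^{2/3}$, and from the third in between. ∎

### A.2 Auxiliary Lemma

The following is a form of the multiplicative weights method (see Arora, Hazan and Kale, 2012).

**Lemma A.1.** *A pair $(x,\bar g)$ satisfying (7) can be computed by solving at most $T=\lceil3R\log2R\rceil$ linearly constrained least squares problems. Any such pair has $\Psi(\tilde x)\le4\Psi(x)$ for all $\tilde x\in\Delta_R$.*

*Proof.* Start from $w^1=(1,\dots,1)\in\mathbb R^R$. In round $s$, put
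$$\pi^s=\frac{w^s}{\|w^s\|_1},\qquad x^s_r=\frac{\pi^s_r}{2}+\frac1{2R},$$
and compute a point $g(s)\in\mathcal G$ attaining $\Psi(x^s)$. If $\Psi(x^s)=0$, then $(x^s,g(s))$ satisfies (7) and we stop. Otherwise set
$$a^s_r=\frac{\ell_r(g(s))}{\Psi(x^s)},\qquad w^{s+1}_r=w^s_r\Big(1+\frac{a^s_r}{2R}\Big).$$
Since $\sum_rx^s_ra^s_r=1$, we have $a^s_r\le2R$ and $\sum_r\pi^s_ra^s_r\le2$. The latter gives $\|w^{T+1}\|_1\le R(1+1/R)^T$. As $1+u\ge2^u$ on $[0,1]$, for each $r$,
$$\frac{\log2}{2R}\sum_{s\le T}a^s_r\le\log w_r^{T+1}\le\log R+\frac TR\le\frac{4T}{3R}.$$
Thus $T^{-1}\sum_sa^s_r\le8/(3\log2)<4$.

Let $\bar g=T^{-1}\sum_sg(s)$, and let $x$ be an $x^s$ with the largest value of $\Psi$. By convexity, $\ell_r(\bar g)\le T^{-1}\sum_sa^s_r\Psi(x^s)\le4\Psi(x)$, which is (7). For the last assertion, $\Psi(\tilde x)\le\sum_r\tilde x_r\ell_r(\bar g)\le4\Psi(x)$. ∎

## Appendix B – Proof of Theorem 4.1

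### B.1 Proof of Theorem 4.1

If $\operatorname{rank}C\le k$, there is nothing to prove. Otherwise $\delta=\delta_k(C)>0$. There are at most $N$ rounds, each taking polynomial time.

Consider one round, with its $t$, $\hat q$, $s$ and $F$. Theorem 3.1 and Lemma B.2 give
$$\Lambda_t(\hat q)\ge\frac{t^2}{64\beta_t\delta^2}. \tag{B.1}$$
By Lemma B.1, $\Lambda_t(\hat q)$ is a sum of $t$ diagonal entries of the pseudoinverse of $\Sigma(\hat q)$. By Ky Fan's maximum principle, it is at most the sum of the $t$ largest eigenvalues of that pseudoinverse. Since $\mu_r/r\ge\mu_s/s$ for $r\le t$,
$$\Lambda_t(\hat q)\le\sum_{r\le t}\frac1{\mu_r}\le\frac s{\mu_s}\sum_{r\le t}\frac1r\le\frac s{\mu_s}\log(eN). \tag{B.2}$$
Because $F\subseteq V$, we have $\sum_j\|\Pi_Fc_j\|^2/\hat q_j=\operatorname{tr}(\Pi_F\Sigma(\hat q))\le s\mu_s$. Put $f(t)=\sqrt{\beta_t}/t$. Then (2), (B.1) and (B.2) yield
$$\sum_j\|\Pi_Fc_j\|\le\sqrt{s\mu_s}\le8\delta\sqrt{\log(eN)}\;s\,f(t). \tag{B.3}$$

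The function $f$ is decreasing, so $sf(t)\le\sum_{r=t-s+1}^tf(r)$. The next round starts with $t-s$ in place of $t$, so these ranges of $r$ are disjoint. Moreover, $c_j-\Pi_Vc_j$ for the final $V$ is the sum of $\Pi_Fc_j$ over the rounds. Summing (B.3) therefore gives
$$\sum_j\|c_j-\Pi_Vc_j\|\le8\delta\sqrt{\log(eN)}\sum_{r=1}^Nf(r).$$

It remains to bound the last sum. For $a>1$ and $u\ge1$, comparison with an integral gives $\sum_{r>u}r^{-a}\le\frac a{a-1}u^{1-a}$. Splitting at $N^{1/3}$ and $N^{2/3}$, we obtain
$$\begin{aligned}\sum_{r=1}^Nf(r)&\le\sum_{r\le N^{1/3}}r^{-1/2}+\sum_{r\le N^{2/3}}r^{-3/4}+N^{1/4}\sum_{r>N^{1/3}}r^{-5/4}+N^{1/2}\sum_{r>N^{2/3}}r^{-3/2}\\&\le(2+4+5+3)N^{1/6}.\end{aligned}$$
The theorem follows because $8\cdot14=112$. ∎

### B.2 Auxiliary Lemmas

In both lemmas, $V\subseteq\operatorname{col}(C)$, and $\Sigma$, $h_i$ and $\Lambda_t$ are given by (3) and (4).

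**Lemma B.1.** *Let $H$ be the Moore–Penrose inverse of $\Sigma(q)$. Then $h_i(q)=H_{ii}$, and $z_i^2\le h_i(q)\,z'\Sigma(q)z$ for all $z\in V$.*

*Proof.* For $z\in V$ and $g\in\mathcal G_i$ we have $z_i=z'Cg$. The Cauchy–Schwarz inequality gives $z_i^2\le(g'D_qg)\,z'\Sigma(q)z$, and minimizing over $g$ proves the second claim. Taking $z=He_i$ gives $H_{ii}^2\le h_i(q)H_{ii}$, so $H_{ii}\le h_i(q)$. Conversely, $g=D_q^{-1}C'He_i$ lies in $\mathcal G_i$ and has $g'D_qg=H_{ii}$. ∎

**Lemma B.2.** *If $\dim V=k+t$ with $t\ge1$, then some $v\in\Delta_m$ satisfies $\Lambda_t(v)\ge t^2/(8\delta_k(C)^2)$.*

*Proof.* Write $C=L+E$, where $\operatorname{rank}L\le k$ and $\|E\|_\square=\delta=\delta_k(C)$. Lemma C.1(ii) provides $u\in\Delta_N$ and $v\in\Delta_m$ with $\|E[u,v]\|_2\le2\delta$. The space $Z=V\cap\ker L'$ has dimension at least $t$. For $z\in Z$,
$$z'\Sigma(v)z=\|D_v^{-1/2}E'z\|^2\le4\delta^2\,z'D_uz. \tag{B.4}$$

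Fix $r\in\{0,\dots,t-1\}$, and let $I$ index the $r$ largest of the numbers $h_i(v)$. The vectors in $Z$ that vanish on $I$ form a space of dimension at least $t-r$. Choose $z^1,\dots,z^{t-r}$ in this space, orthonormal for the inner product given by $D_u$, and put $\rho_i=\sum_a(z^a_i)^2$. Then $\sum_iu_i\rho_i=t-r$, so some $i$ has $\rho_i\ge t-r$. This $i$ is not in $I$.

The vector $z=\sum_az^a_iz^a$ has $z_i=z'D_uz=\rho_i$. By Lemma B.1 and (B.4), $\rho_i^2\le4\delta^2\rho_i\,h_i(v)$. Hence the $(r+1)$th largest of $h_1(v),\dots,h_N(v)$ is at least $(t-r)/(4\delta^2)$. Summing over $r$ gives $\Lambda_t(v)\ge t(t+1)/(8\delta^2)$. ∎

## Appendix C – Proof of Theorem 4.2

### C.1 Proof of Theorem 4.2

If $\operatorname{rank}A\le k$, then $\hat L=A$, and (8) follows from Lemma C.1(iii). So suppose $\operatorname{rank}A>k$. The running time is polynomial by Lemma C.2, Lemma C.4 and Theorem 4.1. We work on the event (6).

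Let $L^\circ$ attain $\delta=\delta_k(A)$. Lemma C.3 gives $\|B-L^\circ\|_\square\le21\delta$. By Lemma C.1(ii), there are $u\in\Delta_n$ and $v\in\Delta_m$ with
$$\sigma_{k+1}(B[u,v])\le\|(B-L^\circ)[u,v]\|_2\le42\delta .$$
Define $\tilde L$ by letting $\tilde L[u,v]$ be the rank-$k$ truncation of $B[u,v]$. Its columns lie in $\operatorname{col}(B)$, and $\|B-\tilde L\|_\square\le42\delta$ by Lemma C.1(i). Since $(B-\tilde L)y\in\operatorname{col}(B)$ for every $y$, the upper bound in (6) gives
$$\delta_k(C)\le\|S(B-\tilde L)\|_\square\le84\delta. \tag{C.1}$$

The columns of $B-\hat L$ also lie in $\operatorname{col}(B)$. The lower bound in (6), Theorem 4.1 and (C.1) yield
$$\|B-\hat L\|_1\le\sum_j\|c_j-\Pi_Vc_j\|_1\le\sqrt N\sum_j\|c_j-\Pi_Vc_j\|\le112\cdot84\,N^{2/3}\sqrt{\log(eN)}\;\delta. \tag{C.2}$$

Now let $L$ have rank at most $k$. Then $\delta\le\|A-L\|_\square$ and $\operatorname{rank}(B-L)\le3k$. By Lemmas C.1(iii) and C.3,
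$$\|B-L\|_1\le2\sqrt{3k}\,\|B-L\|_\square\le42\sqrt{3k}\,\|A-L\|_\square. \tag{C.3}$$
Adding (C.2) and (C.3) and using $N=O(k\log2k)$ proves (8). In both cases, (9) follows from (8), the triangle inequality and $\|\cdot\|_\square\le\|\cdot\|_1$. ∎

### C.2 Auxiliary Lemmas

**Lemma C.1.** *Let $M\in\mathbb R^{n\times m}$.*

*(i) For all $u\in\Delta_n$ and $v\in\Delta_m$, $\|M\|_\square\le\|M[u,v]\|_2$ and $\|M\|_1\le\|M[u,v]\|_F$.*

*(ii) Some $u\in\Delta_n$ and $v\in\Delta_m$ satisfy $\|M[u,v]\|_2\le2\|M\|_\square$.*

*(iii) $\|M\|_1\le2\sqrt{\operatorname{rank}M}\,\|M\|_\square$.*

*Proof.* (i) For sign vectors $x,y$, the vectors $D_u^{1/2}x$ and $D_v^{1/2}y$ have unit length, so $x'My\le\|M[u,v]\|_2$. The second bound is the Cauchy–Schwarz inequality with weights $u_iv_j$.

(ii) We use the factorization form of Grothendieck's theorem, with Krivine's bound $K_G<1.79$ (see Pisier, 2012). It provides probability vectors $\lambda,\nu$ such that
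$$|x'My|\le K_G\|M\|_\square\Big(\sum_i\lambda_ix_i^2\Big)^{1/2}\Big(\sum_j\nu_jy_j^2\Big)^{1/2}\quad\text{for all }x,y .$$
Take $u_i=0.9\lambda_i+0.1/n$ and $v_j=0.9\nu_j+0.1/m$, and note that $1.79/0.9<2$.

(iii) Combine (i) and (ii) with $\|M[u,v]\|_F\le\sqrt{\operatorname{rank}M}\,\|M[u,v]\|_2$. ∎

**Lemma C.2.** *If $\operatorname{rank}A>2k$, then $\Theta$ is convex, and (5) can be solved to accuracy $1/10$ with polynomially many singular value decompositions.*

*Proof.* Let $M(x,y)=\operatorname{diag}(e^{-x_i/2})\,A\operatorname{diag}(e^{-y_j/2})$, and let $\wedge^{2k}$ denote the exterior power. Then
$$\Theta(x,y)=\log\|{\wedge^{2k}}M(x,y)\|_2+k\log\sum_ie^{x_i}+k\log\sum_je^{y_j}.$$
The last two terms are convex. Convexity of the first is a known fact about diagonal scalings (compare Sezginer and Overton, 1990), and we recall a proof. For real $\tilde x,\tilde y$, the map $\zeta\mapsto\wedge^{2k}M(x+\zeta\tilde x,y+\zeta\tilde y)$ is entire and bounded on vertical strips. Its norm depends only on $\operatorname{Re}\zeta$, because $\operatorname{Im}\zeta$ contributes unitary factors. By the three-lines theorem, the logarithm of this norm is convex in $\operatorname{Re}\zeta$.

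At a given point, let $U$ and $W$ hold the top $2k$ left and right singular vectors of $M$. The function $\log|\det(U'M(\cdot,\cdot)W)|$ is smooth near that point, lies below the first term of $\Theta$, and equals it at the point. Its gradient is therefore a subgradient of that term. Writing $U_i$ and $W_j$ for the rows, we obtain a subgradient of $\Theta$ with coordinates
$$kp_i(x)-\tfrac12\|U_i\|^2,\qquad kq_j(y)-\tfrac12\|W_j\|^2 .$$
Its $\ell_1$ norm, and hence its Euclidean norm, is at most $4k$. The box in (5) has diameter at most $D=\sqrt{n+m}\,\log(3(n+m))$. The projected subgradient method thus reaches accuracy $1/10$ in $O(k^2D^2)$ iterations (Nesterov, 2004, Section 3.2). ∎

**Lemma C.3.** *The matrix $B$ of Step 1 has rank at most $2k$ and satisfies $\|A-B\|_\square\le20\,\delta_k(A)$.*

*Proof.* We may assume $\operatorname{rank}A>2k$. Let $p,q$ be the computed weights, and write $\sigma_l=\sigma_l(A[p,q])$. Let $L^\circ$ attain $\delta=\delta_k(A)$, and choose $u,v$ for $A-L^\circ$ by Lemma C.1(ii).

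The numbers $p_i+u_i+1/n$ lie in $[1/n,3]$, and the numbers $q_j+v_j+1/m$ lie in $[1/m,3]$. Their logarithms form a point of the box in (5), whose weights are
$$\tilde p_i=\frac{p_i+u_i+1/n}3,\qquad\tilde q_j=\frac{q_j+v_j+1/m}3 .$$
Since $\tilde p\ge p/3$ and $\tilde q\ge q/3$, we have $\sigma_l(A[\tilde p,\tilde q])\le3\sigma_l$ for every $l$. Since $\tilde p\ge u/3$ and $\tilde q\ge v/3$, for $l>k$ we have
$$\sigma_l(A[\tilde p,\tilde q])\le\|(A-L^\circ)[\tilde p,\tilde q]\|_2\le6\delta .$$
Comparing the computed point with this one gives
$$\sum_{l\le k}\log\sigma_l+k\log\sigma_{2k}\le\sum_{l\le2k}\log\sigma_l\le\sum_{l\le k}\log(3\sigma_l)+k\log(6\delta)+\frac1{10}.$$
Hence $\sigma_{2k}\le18e^{1/10}\delta<20\delta$. By Lemma C.1(i), $\|A-B\|_\square\le\sigma_{2k+1}\le20\delta$. ∎

**Lemma C.4 (Cohen and Peng).** *Given a basis of a subspace $X\subseteq\mathbb R^n$ of dimension $d\ge1$, a randomized polynomial-time algorithm returns $S\in\mathbb R^{N\times n}$ with $N=O(d\log2d)$ such that, with probability at least $9/10$, $\|x\|_1\le\|Sx\|_1\le2\|x\|_1$ for all $x\in X$.*

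*Proof.* Apply Theorems 1.1 and 2.3 of Cohen and Peng (2015) with $\varepsilon=2/5$, and multiply the sampling matrix by $7/5$. ∎
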